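\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title{An explicit construction of large tripartite Bell violations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the advantage that entanglement gives to three players in an XOR game.
For every $\epsilon>0$, we construct in deterministic time polynomial in $d$ a game whose entangled bias exceeds its classical bias by a factor of $d^{1/2-\epsilon}$, where $d$ is the local dimension of the third player.
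The exponent $1/2$ is best possible, and it was previously reached only by random games.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a nonzero real $Q_1\times Q_2\times Q_3$ array, and let $\|T\|_1$ be the sum of the absolute values of its entries.
In the \textit{three-player XOR game} defined by $T$, a referee draws $(x,y,z)$ with probability $|T_{xyz}|/\|T\|_1$ and sends one index to each player.
Each player answers with a sign, and they win if the product of their answers is the sign of $T_{xyz}$.
The \textit{classical bias} of the game is
\[
\bias(T)=\frac1{\|T\|_1}\max_{a_x,b_y,c_z\in\{\pm1\}}\sum_{x,y,z}T_{xyz}\,a_xb_yc_z.
\]
An \textit{entangled strategy} consists of a unit vector $\psi\in\C^{d_1}\otimes\C^{d_2}\otimes\C^{d_3}$ and Hermitian matrices $O_x,O'_y,O''_z$ with eigenvalues in $\{\pm1\}$, acting on the three factors. Its bias is
\[
\frac1{\|T\|_1}\sum_{x,y,z}T_{xyz}\big\langle\psi,(O_x\otimes O'_y\otimes O''_z)\psi\big\rangle.
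\]
The ratio of this number to $\bias(T)$ is called the \textit{violation}, since it is the factor by which the strategy violates the Bell inequality with coefficients $T$.
See~\cite{PV} for a survey.

For two players, Tsirelson~\cite{Tsirelson} showed that the violation never exceeds Grothendieck's constant.
For three players, P\'erez-Garc\'ia, Wolf, Palazuelos, Villanueva and Junge~\cite{PWPVJ} proved that it can be of order $\sqrt d$ with $d_3=d$, and that it is $O(\sqrt{d_3})$ however large the other parameters are.
Bri\"et and Vidick~\cite{BV} then obtained a violation of $\sqrt d/\operatorname{polylog}d$ with local dimension $d$ and $d^2$ questions for every player; see also~\cite{Pisier}.

All of these games are random, which leaves the problem of constructing large violations explicitly.
An exhaustive search through the random examples gives a violation that is only polylogarithmic in the running time, and we know of no earlier deterministic construction in which it is a power of the running time.
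One difficulty is that the familiar explicit states cannot be used: GHZ states of any dimension, and also stabilizer states, only give bounded violations~\cite{BBLV}.

A similar gap between random and explicit constructions occurs for restricted isometries.
There, Bandeira, Mixon and Moreira~\cite{BMM} showed that a conjectured discrepancy estimate for subsets of $\F_p$ of size $p^\alpha$, for any single $\alpha<1/2$, gives operator norm bounds beyond the square-root bottleneck.
They pass from sets to arbitrary vectors by way of flat vectors, as in~\cite{BDFKK}.
We apply this idea to XOR games.
In our setting, a theorem of Bourgain~\cite{Bourgain} can take the place of the conjecture, and the small gain that comes from $\alpha<1/2$ can be iterated.
The outcome is an unconditional construction, in deterministic time polynomial in $d$, of a violation of $d^{1/2-\epsilon}$ with $d_3=d$ and $Q_3=d^2$.

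\section{The Pauli game}

We write $[n]=\{1,\dots,n\}$.
For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm.
All algorithms are deterministic.
The degree of a polynomial running time, and the meaning of ``sufficiently large,'' may depend on the parameters that have been fixed.

When $N$ is a power of $2$, let $\mathcal P_N$ be the set of all tensor products of $\log_2N$ matrices from the list
\[
\begin{bmatrix}1&0\\0&1\end{bmatrix},\qquad
\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad
\begin{bmatrix}0&-i\\i&0\end{bmatrix},\qquad
\begin{bmatrix}1&0\\0&-1\end{bmatrix}.
\]
These $N^2$ \textit{Pauli matrices} are Hermitian with eigenvalues in $\{\pm1\}$.
They form an orthogonal basis of $\C^{N\times N}$, and each has Frobenius norm $\sqrt N$.

Let $d$ also be a power of $2$, and let $U_1,\dots,U_d$ and $V_1,\dots,V_d$ be real symmetric $N\times N$ matrices.
Define $g,g'\in\R^N\otimes\R^N\otimes\R^d$ by $g[x,y,j]=U_j[x,y]$ and $g'[x,y,j]=V_j[x,y]$, and put $G=g(g')^\top+g'g^\top$.
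The \textit{Pauli game} of the two families has questions $(P,P',P'')\in\mathcal P_N\times\mathcal P_N\times\mathcal P_d$ and real coefficients
\[
T_{PP'P''}=\tr\big(G(P\otimes P'\otimes P'')\big).
\]
This way of turning an operator into a game is due to Bri\"et and Vidick~\cite{BV}.
States whose slices are random unitary matrices appear in~\cite{PWPVJ}, and a pair of independent random tensors is used in~\cite{Pisier}.

We will see that the classical bias is governed by $\|\sum_{i,j}Z_{ij}U_i\otimes V_j\|/\|Z\|_F$.
With the normalization $\tr U_j^2=\tr V_j^2=N$, we need this ratio to be much smaller than $\sqrt d$ for every $Z\neq0$.
This fails whenever the two families coincide, since $\|\sum_jV_j\otimes V_j\|\geq d$.
We therefore ask for a family that behaves well against all matrix coefficients of a prescribed size.
The three properties that concern us are as follows.

\begin{definition}
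We use the following abbreviations.
\begin{itemize}
\item[(a)]
$\operatorname{Discrepancy}[\alpha,\beta]$ means that for every sufficiently large $\ell$, one can compute in time $2^{O(\ell)}$ a function $f\colon\{0,1\}^\ell\times\{0,1\}^\ell\to\{0,1\}^{\lfloor\beta\ell\rfloor}$ such that
\[
\bigg|\frac{\#\{(x,y)\in X\times Y:f(x,y)\in Z\}}{|X||Y|}-\frac{|Z|}{2^{\lfloor\beta\ell\rfloor}}\bigg|\leq2^{-\beta\ell}
\]
for all $X,Y\subseteq\{0,1\}^\ell$ with $|X|,|Y|\geq2^{\alpha\ell}$ and all $Z\subseteq\{0,1\}^{\lfloor\beta\ell\rfloor}$.
\item[(b)]
$\operatorname{Euclidean}[\epsilon]$ means that for every fixed positive integer $C$ and every sufficiently large $n$, one can construct in time polynomial in $n$ symmetric rational $N\times N$ matrices $V_1,\dots,V_n$, with $N$ a power of $2$ and $\tr V_j^2=N$ for every $j$, such that
\begin{equation}\label{eq_euclid}
\bigg\|\sum_{j=1}^na_j\otimes V_j\bigg\|\leq n^\epsilon\bigg(\sum_{j=1}^n\|a_j\|^2\bigg)^{1/2}
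\end{equation}
for all $D\leq n^C$ and all $a_1,\dots,a_n\in\C^{D\times D}$.
\item[(c)]
$\operatorname{Violation}[\gamma]$ means that for every sufficiently large power of two $d$, one can construct in time polynomial in $d$ a three-player XOR game with $Q_3=d^2$, together with an entangled strategy with $d_3=d$ whose violation is at least $d^\gamma$.
\end{itemize}
\end{definition}

In (c), the state is output as a rational vector, up to normalization.
Inequality \eqref{eq_euclid} holds, with $2$ in place of $n^\epsilon$, for the generators of a free group in its regular representation~\cite{HP}.
Finite models of these generators were derandomized in~\cite{OW} when their number is fixed, whereas we need their number to be a power of their size.

Statement (a) is a two-set, many-valued analogue of the estimate for the Paley graph that is assumed in~\cite{BMM}.
It says that $f$ is a two-source extractor, and it is known for some $\alpha$ below $1/2$:

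\begin{theorem}[Bourgain~\cite{Bourgain}; see also~\cite{Rao}]\label{thm_bourgain}
There exist $0<\alpha<1/2$ and $\beta>0$ for which $\operatorname{Discrepancy}[\alpha,\beta]$ holds.
\end{theorem}

We show that any such estimate leads to violations with a nearly optimal exponent.

\begin{theorem}[Main Result]\label{thm_main}
The implications \textup{(a)}$\Rightarrow$\textup{(b)}$\Rightarrow$\textup{(c)} hold among the statements below.
\begin{itemize}
\item[(a)] $\operatorname{Discrepancy}[\alpha,\beta]$ for some $0<\alpha<1/2$ and $\beta>0$.
\item[(b)] $\operatorname{Euclidean}[\epsilon]$ for every $\epsilon>0$.
\item[(c)] $\operatorname{Violation}[1/2-\epsilon]$ for every $\epsilon>0$.
\end{itemize}
By Theorem~\ref{thm_bourgain}, all three statements are therefore true.
\end{theorem}

The upper bound in~\cite{PWPVJ} shows that $\operatorname{Violation}[\gamma]$ is false for $\gamma>1/2$.
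Since our games have size polynomial in $d$, we also obtain explicit violations of $Q^c$ with at most $Q$ questions per player, for an absolute constant $c>0$.
In this parameter we do not match the random games of~\cite{BV}, which allow any $c<1/4$: our first two players have many more questions than the third, and our value of $c$ is very small.

The scalar case of \eqref{eq_euclid} also gives explicit states that are nearly as far from product states as possible.
Indeed, the unit vector $g'/\sqrt{Nd}$ has inner product at most $d^\epsilon/\sqrt{Nd}$ in absolute value with every unit product vector.
On the other hand, every unit vector in $\C^N\otimes\C^N\otimes\C^d$ has a slice of operator norm at least $1/\sqrt{Nd}$.

The second implication is short and we give it here. The first one occupies Section~\ref{sec_main}.

\begin{proof}[Proof of (b)$\Rightarrow$(c) in Theorem~\ref{thm_main}]
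Fix $\epsilon>0$.
Apply $\operatorname{Euclidean}[\epsilon]$ with $n=d$ and $C=1$ to get $U_1,\dots,U_d$.
These matrices have size at most $d^{C'}$ for some fixed integer $C'$.
Apply $\operatorname{Euclidean}[\epsilon]$ again, now with $C=C'$, to get $V_1,\dots,V_d$.
For every $Z\in\C^{d\times d}$, two uses of \eqref{eq_euclid} give
\begin{equation}\label{eq_twofamilies}
\bigg\|\sum_{i,j}Z_{ij}U_i\otimes V_j\bigg\|
\leq d^\epsilon\bigg(\sum_j\Big\|\sum_iZ_{ij}U_i\Big\|^2\bigg)^{1/2}
\leq d^{2\epsilon}\|Z\|_F.
\end{equation}
Tensoring the smaller family with an identity matrix does not affect \eqref{eq_twofamilies}, so we may assume that both families have the same size $N$.
Then $\|g\|^2=\|g'\|^2=Nd$.
After changing the sign of every $V_j$ if necessary, we also have $\langle g,g'\rangle\geq0$.
Let $T$ be the Pauli game of the two families.

Let the players share $\psi=(g+g')/\|g+g'\|$, and let each of them measure the Pauli matrix received as a question.
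Expanding $G$ in the Pauli basis, we have
\[
\sum_{P,P',P''}T_{PP'P''}\,P\otimes P'\otimes P''=N^2d\,G.
\]
Since $G\psi=(Nd+\langle g,g'\rangle)\psi$, the array $T$ is nonzero and this strategy has bias at least $N^3d^2/\|T\|_1$.

Now take any signs $a_P,b_{P'},c_{P''}$, and put $X=\sum a_PP$, $Y=\sum b_{P'}P'$ and $Z=\sum c_{P''}P''$.
These matrices are Hermitian, with $\|X\|_F=\|Y\|_F=N^{3/2}$ and $\|Z\|_F=d^{3/2}$.
Writing $\operatorname{vec}(X)$ for the vector of entries of $X$, we get
\begin{align*}
\sum_{P,P',P''}T_{PP'P''}\,a_Pb_{P'}c_{P''}
&=2\operatorname{Re}\big(g^\top(X\otimes Y\otimes Z)g'\big)\\
&=2\operatorname{Re}\bigg(\operatorname{vec}(X)^\top\Big(\sum_{i,j}Z_{ij}U_i\otimes V_j\Big)\operatorname{vec}(Y)\bigg)
\leq2N^3d^{3/2+2\epsilon},
\end{align*}
by \eqref{eq_twofamilies}.
Hence the violation is at least $\frac12d^{1/2-2\epsilon}$, which exceeds $d^{1/2-3\epsilon}$ for large $d$.
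The game and the strategy are computed from the two families in polynomial time, and $\epsilon$ was arbitrary.
\end{proof}

\section{Discrepancy produces Euclidean families}\label{sec_main}

Throughout this section we assume $\operatorname{Discrepancy}[\alpha,\beta]$ for some fixed $\alpha<1/2$ and $\beta>0$.
We will keep track of the best constant in \eqref{eq_euclid}.

\begin{definition}
For a family $V=(V_1,\dots,V_n)$ of square matrices of the same size, let
\[
B_D(V)=\sup\bigg\{\Big\|\sum_ja_j\otimes V_j\Big\|:a_j\in\C^{D\times D},\ \sum_j\|a_j\|^2\leq1\bigg\}.
\]
\end{definition}

The family $V_j=1$ has $B_D(V)\leq\sqrt n$, and we will lower this bound by a small power of $n$ at a time.
We first construct sign patterns which, for any given coefficients, reduce the norm of the sum with very few exceptions.
We then place these patterns on the diagonal in several mutually unbiased bases.
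Because $\alpha<1/2$, the number of exceptions is below the square root of the dimension, and in that range their contribution is controlled by coherence alone.
Mutually unbiased bases and extractors were combined earlier, in a different way, for embeddings into $\ell_1$~\cite{Indyk} and for uncertainty relations~\cite{FHS}.

We use an expander and an extractor of Guruswami, Umans and Vadhan.

\begin{proposition}[{\cite[Theorems~3.3 and~1.5]{GUV}}]\label{prop_GUV}
\leavevmode
\begin{itemize}
\item[(i)]
Let $q$ and $h$ be powers of $2$, and let $\kappa,m$ be positive integers.
There is a map $\Gamma\colon\F_q^\kappa\times\F_q\to\F_q^m$, computable in time polynomial in $q^\kappa$, $m$ and $h$, such that
\[
\sum_{u\in\F_q}|\Gamma(J,u)|\geq(q-\kappa mh)|J|
\qquad\text{for all }J\subseteq\F_q^\kappa\text{ with }|J|\leq h^m.
\]
\item[(ii)]
There is an absolute constant $c_0$ with the following property.
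For every positive integer $m$ and every $0<\delta<1/2$, there is a map $\Ext\colon\{0,1\}^{8m}\times\{0,1\}^e\to\{0,1\}^m$ with $e\leq c_0\log_2(m/\delta)$, computable in time polynomial in $m/\delta$, such that
\[
\Pr_{x\in X,\ y\in\{0,1\}^e}\big[\Ext(x,y)\in F\big]\leq\frac{|F|}{2^m}+\delta
\]
for all $F\subseteq\{0,1\}^m$ and all $X\subseteq\{0,1\}^{8m}$ with $|X|\geq2^{2m}$.
Here $x$ and $y$ are uniform and independent.
\end{itemize}
\end{proposition}

We also need two standard facts about limited independence.
First, if $n\leq2^b$, then $n$ uniform signs that are $2k$-wise independent can be generated from $2kb$ bits.
To do so, evaluate a random polynomial of degree less than $2k$ at $n$ distinct points of $\F_{2^b}$ and apply $(-1)^{\Tr(\cdot)}$, where $\Tr$ is the trace to $\F_2$.
Second, for such signs $\tau_j$ and any $b_j\in\C^{D\times D}$ with $\sum_j\|b_j\|^2\leq1$, the sum $S=\sum_j\tau_jb_j$ satisfies
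\begin{equation}\label{eq_moment}
\mathbb E\|S\|^{2k}\leq\mathbb E\tr\big((SS^*)^k\big)\leq D(2k)^k.
\end{equation}
Indeed, a term in the expansion of the trace has mean zero unless its $2k$ indices can be matched in equal pairs.
There are at most $(2k)^k$ matchings, and the terms that fit a given matching have total absolute value at most $D(\sum_j\|b_j\|^2)^k$.

The next lemma supplies the sign patterns.
It is essential that the exponent $\rho$ does not depend on $C$.

\begin{lemma}\label{lemma_signs}
There is a constant $\rho>0$, depending only on $\alpha$ and $\beta$, for which the following holds.
Fix a positive integer $C$, let $r$ be a sufficiently large power of $4$, and let $n\leq r^C$.
In time polynomial in $r$, one can construct a set $W=W_1\times W_2\times W_3$ and a function $\sigma\colon W\times[n]\to\{\pm1\}$ with these properties:
\begin{itemize}
\item[(i)]
Each $|W_i|$ is a power of $4$ and is at least $r^2$, and $\sum_{w\in W}\sigma(w,j)=0$ for every $j$.
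\item[(ii)]
Let $b_1,\dots,b_n$ be complex square matrices of a common size at most $r^C$, and suppose that $\|b_j\|^2\leq\mu_j$, where $\sum_j\mu_j\leq1$.
Then there are sets $E_i\subseteq W_i$ with $|E_i|\leq\sqrt{|W_i|}/r$ such that, for every $w=(w_1,w_2,w_3)$ with $w_i\notin E_i$ for all $i$, some $I\subseteq[n]$ satisfies
\[
\sum_{j\in I}\mu_j\leq\frac5{r^2}
\qquad\text{and}\qquad
\bigg\|\sum_{j\notin I}\sigma(w,j)b_j\bigg\|\leq r^\rho.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The first two coordinates of $w$ will sort the indices $j$ into buckets, and the third will choose the signs in each bucket.
Fix an integer $s\geq\max\{3,c_0\}$ with $\alpha\leq1/2-1/s$ and $\beta\geq1/s$, and put
\[
\rho=3s^2,\qquad\delta=r^{-2},\qquad q=r^{4s},\qquad h=r^{2s-4},\qquad K=h^{3s}.
\]
Let $\kappa=C+3s$ and regard $[n]$ as a subset of $\F_q^\kappa$.
Let $\Gamma\colon\F_q^\kappa\times\F_q\to\F_q^{3s}$ be given by Proposition~\ref{prop_GUV}(i).

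Identify $\F_q^{3s}$ with $\{0,1\}^\ell$.
Then $2^{\ell/s}=q^3$ and $K=2^{\ell/2}/q^3\geq2^{\alpha\ell}$.
Take the function provided by $\operatorname{Discrepancy}[\alpha,\beta]$ and keep the first $\log_2q$ bits of its output.
This gives $f\colon\F_q^{3s}\times\F_q^{3s}\to\F_q$ such that
\begin{equation}\label{eq_disc}
\Pr_{z\in X,\ v\in X'}\big[f(z,v)=y\big]\leq\frac1q+\frac1{q^3}\leq\frac2q
\qquad\text{whenever }|X|,|X'|\geq K\text{ and }y\in\F_q.
\end{equation}

Let $k=C+4s+2$, and define $m$ by $2^m=r^{2kC}q^{3s}$.
As $m\geq2kC\log_2r$, we can construct $\tau\colon\{0,1\}^m\times[n]\to\{\pm1\}$ so that the signs $\tau(t,1),\dots,\tau(t,n)$ are uniform and $2k$-wise independent when $t$ is uniform.
Let $\Ext$ be given by Proposition~\ref{prop_GUV}(ii) for this $m$ and $\delta$.
For large $r$ we have $m\leq r$, and so $e\leq3c_0\log_2r\leq\log_2q$.
Ignoring the extra bits, we may take the second argument of $\Ext$ to range over $\F_q$.

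Now set $W_1=\F_q$, $W_2=\F_q^{3s}$ and $W_3=\{0,1\}^{8m}\times\{0,1\}^2$.
For $w=(u,v,(x,\theta))$, define
\[
y_{uv}(j)=f\big(\Gamma(j,u),v\big),
\qquad
\sigma(w,j)=(-1)^{\theta_1}\,\tau\big(\Ext(x,y_{uv}(j)),j\big).
\]
All of this is computable in time polynomial in $r$.
The sizes are as required in (i), and flipping $\theta_1$ shows that $\sum_w\sigma(w,j)=0$.
We verify (ii) in four steps.

\medskip

\noindent\textbf{Step I.} Reduction to flat weights.

Let $H=\{j\in[n]:\mu_j>1/K\}$.
Then $|H|\leq K$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_heavy}
\sum_{j\in H}\|b_j\|\leq\sqrt K.
\end{equation}
Since $q^\kappa\geq K$, there is a probability measure $\nu$ on $\F_q^\kappa$ whose atoms are all at most $1/K$ and which satisfies $\nu(j)\geq\mu_j$ for $j\in[n]\setminus H$.
The probability measures with atoms at most $1/K$ form a polytope whose vertices are the uniform measures on $K$-element sets (see~\cite{CG}).
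Thus we may write
\[
\nu=\sum_{|J|=K}\lambda_J\frac{1_J}K,
\qquad\lambda_J\geq0,\qquad\sum_J\lambda_J=1.
\]

\medskip

\noindent\textbf{Step II.} The set $E_1$.

For $u\in\F_q$, let $L(u)=\sum_J\lambda_J(1-|\Gamma(J,u)|/K)\geq0$.
Proposition~\ref{prop_GUV}(i) gives $\sum_uL(u)\leq3s\kappa h$.
Hence, for large $r$, the set $E_1=\{u:L(u)>\delta\}$ satisfies
\[
|E_1|\leq3s\kappa\,r^{2s-2}\leq r^{2s-1}=\sqrt{|W_1|}/r.
\]
For each $J$ and $u$, choose a $K$-element set $X_{J,u}\subseteq\F_q^{3s}$ that contains $\Gamma(J,u)$, and put $\nu_u=\sum_J\lambda_J1_{X_{J,u}}/K$.
For any $Z\subseteq\F_q^{3s}$, the number of $j\in J$ with $\Gamma(j,u)\in Z$ is at most $|Z\cap X_{J,u}|+K-|\Gamma(J,u)|$.
Averaging over $J$, we get
\begin{equation}\label{eq_condense}
\nu\{j:\Gamma(j,u)\in Z\}\leq\nu_u(Z)+\delta
\qquad\text{for all }u\notin E_1.
\end{equation}

\medskip

\noindent\textbf{Step III.} The set $E_2$.

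For $u,y\in\F_q$, let $X'_{u,y}$ be the set of $v\in W_2$ for which $\nu_u\{z:f(z,v)=y\}>2/q$.
This set has fewer than $K$ elements.
Otherwise, we could apply \eqref{eq_disc} to each pair $X_{J,u},X'_{u,y}$ and average with the weights $\lambda_J$, and the result would contradict the definition of $X'_{u,y}$.
The union $E_2$ of all the sets $X'_{u,y}$ therefore satisfies
\[
|E_2|\leq q^2K=\sqrt{|W_2|}/q\leq\sqrt{|W_2|}/r.
\]
If $u\notin E_1$ and $v\notin E_2$, then \eqref{eq_condense} gives
\begin{equation}\label{eq_buckets}
\nu\{j:y_{uv}(j)\in Y\}\leq\frac{2|Y|}q+\delta
\qquad\text{for all }Y\subseteq\F_q.
\end{equation}

\medskip

\noindent\textbf{Step IV.} The set $E_3$.

Here we use the extractor as a sampler, following~\cite{Zuckerman}.
For $u\in W_1$, $v\in W_2$, $y\in\F_q$ and $t\in\{0,1\}^m$, put
\[
S_{uvy}(t)=\sum_{\substack{j\in[n]\setminus H\\y_{uv}(j)=y}}\tau(t,j)b_j.
\]
By \eqref{eq_moment} and Markov's inequality, once $r\geq2k$ we have
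\[
\Pr_t\big[\|S_{uvy}(t)\|>r\big]\leq r^C(2k)^kr^{-2k}\leq r^{C-k}=\delta/q.
\]
So the set $F_{uv}$ of those $t$ for which $\|S_{uvy}(t)\|>r$ for some $y$ has at most $\delta2^m$ elements.
Call $x\in\{0,1\}^{8m}$ \textit{bad} for $(u,v)$ if $\Ext(x,y)\in F_{uv}$ for more than $2\delta q$ values of $y$.
By Proposition~\ref{prop_GUV}(ii), fewer than $2^{2m}$ strings are bad for any given pair.
Let $E_3$ consist of all $(x,\theta)$ such that $x$ is bad for some pair.
Since $2^{2m}\geq q^{6s}\geq2rq^{3s+1}$, we have
\[
|E_3|\leq4q^{3s+1}2^{2m}\leq2^{4m+1}/r=\sqrt{|W_3|}/r.
\]

To finish, suppose that $u\notin E_1$, $v\notin E_2$ and $(x,\theta)\notin E_3$.
Let
\[
Y=\{y\in\F_q:\Ext(x,y)\in F_{uv}\},
\qquad
I=\{j\in[n]\setminus H:y_{uv}(j)\in Y\}.
\]
Then $|Y|\leq2\delta q$, and \eqref{eq_buckets} gives $\sum_{j\in I}\mu_j\leq5\delta$.
By \eqref{eq_heavy} and the definition of $F_{uv}$,
\[
\bigg\|\sum_{j\notin I}\sigma(w,j)b_j\bigg\|
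\leq\sqrt K+\sum_{y\notin Y}\big\|S_{uvy}(\Ext(x,y))\big\|
\leq r^{3s^2-6s}+r^{4s+1}\leq r^\rho.\qedhere
\]
\end{proof}

Tensoring $V_j$ with the diagonal matrix of the signs $\sigma(\cdot,j)$ would gain nothing, because the norm of a block diagonal matrix is that of its worst block.
Summing over $r$ mutually unbiased bases removes this obstacle.

\begin{lemma}\label{lemma_round}
Fix a positive integer $C$ and $\eta>0$, let $r$ be a sufficiently large power of $4$, and let $n\leq r^C$.
In time polynomial in $r$, one can construct symmetric rational matrices $M_1,\dots,M_n$ of a common size $N'$, a power of $2$, with $\tr M_j^2=N'$ and $\|M_j\|\leq r^\eta$, which have the following property.
If $V_1,\dots,V_n$ are $N\times N$ matrices with $\|V_j\|\leq r$, and $DN\leq r^C$, then the family $V'_j=V_j\otimes M_j$ satisfies
\begin{equation}\label{eq_round}
B_D(V')\leq r^{\rho+3/2}+\frac9{\sqrt r}B_D(V).
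\end{equation}
\end{lemma}

\begin{proof}
Take $W$ and $\sigma$ from Lemma~\ref{lemma_signs}, and let $N'=|W|$.
We use a standard family of real mutually unbiased bases (compare~\cite{CCKS}).
For $i=1,2,3$, let $q_i=\sqrt{|W_i|}\geq r$, identify $W_i$ with $\F_{q_i}^2$, and identify $[r]$ with a subset of $\F_{q_i}$.
For $l\in[r]$ and $(a,b)\in W_i$, define a vector in $\R^{W_i}$ by
\[
\varphi^{(i)}_{l,(a,b)}(x,y)=q_i^{-1}(-1)^{\Tr(lxy+ax+by)}.
\]
For each $l$ these vectors form an orthonormal basis.
Two vectors with different values of $l$ have inner product $\pm1/q_i$, since the sum over $x$ vanishes for all but one value of $y$.
For $w\in W$, let
\[
\varphi_{l,w}=\varphi^{(1)}_{l,w_1}\otimes\varphi^{(2)}_{l,w_2}\otimes\varphi^{(3)}_{l,w_3}.
\]
This gives $r$ orthonormal bases of $\R^W$, with $\langle\varphi_{l,w},\varphi_{l',w'}\rangle^2=1/N'$ whenever $l\neq l'$.

For signs $\xi_{jl}$ still to be chosen, define
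\[
R_{jl}=\sum_{w\in W}\sigma(w,j)\varphi_{l,w}\varphi_{l,w}^\top,
\qquad
M_j=\frac1{\sqrt r}\sum_{l=1}^r\xi_{jl}R_{jl}.
\]
Each $R_{jl}$ is a symmetric orthogonal matrix with rational entries, and $\sqrt r$ is an integer.
For $l\neq l'$, Lemma~\ref{lemma_signs}(i) gives
\[
\tr(R_{jl}R_{jl'})=\frac1{N'}\Big(\sum_w\sigma(w,j)\Big)^2=0.
\]
Thus $\tr M_j^2=N'$ for every choice of signs.
Fix an integer $k$ such that $N'\leq r^{\eta k}$ for all large $r$.
For each $j$, let $(\xi_{j1},\dots,\xi_{jr})$ run over a $2k$-wise independent sample space of size $r^{2k}$.
By \eqref{eq_moment}, some point of this space gives $\tr M_j^{2k}\leq N'(2k)^k$, and we find one in polynomial time by computing all the traces.
With this choice, $\|M_j\|\leq r^{\eta/2}\sqrt{2k}\leq r^\eta$ for large $r$.

It remains to prove \eqref{eq_round}.
Write $B=B_D(V)$, and let $a_j\in\C^{D\times D}$ satisfy $\sum_j\|a_j\|^2\leq1$.
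Then
\begin{equation}\label{eq_expand}
\sum_ja_j\otimes V'_j=\frac1{\sqrt r}\sum_{l=1}^r\sum_{w\in W}X_{l,w}\otimes\varphi_{l,w}\varphi_{l,w}^\top,
\qquad\text{where}\quad
X_{l,w}=\sum_j\sigma(w,j)\xi_{jl}\,a_j\otimes V_j.
\end{equation}
By the definition of $B$, we always have $\|X_{l,w}\|\leq B$.
For each $l$, apply Lemma~\ref{lemma_signs}(ii) with $b_j=\xi_{jl}\,a_j\otimes V_j/r$ and $\mu_j=\|a_j\|^2$, and denote the resulting sets by $E_{l,i}$.
Call $(l,w)$ \textit{exceptional} if $w_i\in E_{l,i}$ for some $i$.

If $(l,w)$ is not exceptional, we split $X_{l,w}$ according to the set $I$ from the lemma.
The part outside $I$ has norm at most $r^{\rho+1}$.
The part inside $I$ has norm at most $B(\sum_{j\in I}\|a_j\|^2)^{1/2}\leq\sqrt5B/r$.
For fixed $l$, the terms in \eqref{eq_expand} are the blocks of a block diagonal matrix.
So the pairs that are not exceptional contribute to \eqref{eq_expand} a matrix of norm at most
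\begin{equation}\label{eq_typical}
\frac1{\sqrt r}\cdot r\cdot\bigg(r^{\rho+1}+\frac{\sqrt5B}r\bigg)=r^{\rho+3/2}+\frac{\sqrt5B}{\sqrt r}.
\end{equation}

Next, let $\Phi$ be the matrix whose columns are the $\varphi_{l,w}$ with $(l,w)$ exceptional.
These pairs contribute $r^{-1/2}(\mathrm{Id}\otimes\Phi)\Delta(\mathrm{Id}\otimes\Phi)^\top$, where $\Delta$ is block diagonal with blocks $X_{l,w}$.
The norm of this contribution is at most $B\|\Phi\Phi^\top\|/\sqrt r$.
Let $\Phi_i$ be the matrix whose columns are the $\varphi^{(i)}_{l,w_i}$ with $l\in[r]$ and $w_i\in E_{l,i}$.
Comparing diagonal entries in the $l$th basis and then summing over $l$, we obtain
\[
\Phi\Phi^\top\preceq
\Phi_1\Phi_1^\top\otimes\mathrm{Id}\otimes\mathrm{Id}
+\mathrm{Id}\otimes\Phi_2\Phi_2^\top\otimes\mathrm{Id}
+\mathrm{Id}\otimes\mathrm{Id}\otimes\Phi_3\Phi_3^\top
\]
in the positive semidefinite order.
The matrix $\Phi_i$ has at most $r\cdot q_i/r=q_i$ columns.
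They have unit norm, and their pairwise inner products are at most $1/q_i$ in absolute value.
Gershgorin's theorem gives $\|\Phi_i^\top\Phi_i\|\leq2$, and hence $\|\Phi\Phi^\top\|\leq6$.
Adding $6B/\sqrt r$ to \eqref{eq_typical} proves \eqref{eq_round}.
\end{proof}

A bounded number of applications of Lemma~\ref{lemma_round} completes the construction.

\begin{proof}[Proof of (a)$\Rightarrow$(b) in Theorem~\ref{thm_main}]
Fix $\epsilon>0$ and a positive integer $C$.
Padding the coefficients with zeros, it suffices to prove \eqref{eq_euclid} for $D=n^C$.
Let $r$ be the largest power of $4$ with $r^{\rho+2}\leq n^\epsilon$.
There is a fixed integer $C_1$ such that $n\leq D\leq r^{C_1}$ for all large $n$.
Put $t=2C_1$ and $\eta=1/t$.

Start with the $1\times1$ matrices $V^{(0)}_j=1$, for which $B_D(V^{(0)})\leq\sqrt n\leq r^{C_1/2}$.
Suppose that $0\leq i<t$ and that we have constructed symmetric rational matrices $V^{(i)}_j$, whose size $N_i$ is a power of $2$ bounded by a fixed power of $r$, with
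\[
\tr\big((V^{(i)}_j)^2\big)=N_i
\qquad\text{and}\qquad
\|V^{(i)}_j\|\leq r^{i/t}\leq r.
\]
Choose a fixed integer $C'\geq C_1$ with $DN_i\leq r^{C'}$.
Apply Lemma~\ref{lemma_round} with $C'$ and $\eta$, and let $V^{(i+1)}_j=V^{(i)}_j\otimes M_j$.
The new family has the same properties with $i+1$ in place of $i$, and
\[
B_D(V^{(i+1)})\leq r^{\rho+3/2}+\frac9{\sqrt r}B_D(V^{(i)}).
\]
The constant $C'$ grows from one round to the next, but $\rho$ does not, and the number of rounds was fixed in advance.
So the whole construction takes time polynomial in $n$.
For large $n$ we have $9/\sqrt r\leq1/2$, and therefore
\[
B_D(V^{(t)})\leq2r^{\rho+3/2}+\bigg(\frac9{\sqrt r}\bigg)^{2C_1}r^{C_1/2}\leq r^{\rho+2}\leq n^\epsilon
\]
once $n$ is sufficiently large.
The family $V^{(t)}$ thus establishes $\operatorname{Euclidean}[\epsilon]$.
\end{proof}

\end{document}
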